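# The optimal trade-off between sparsity and dimension for oblivious subspace embeddings

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how many rows $m$ an oblivious subspace embedding with $s$ nonzeros per column needs at constant failure probability. The answer holds for every dimension $d$, distortion $\varepsilon\le 1/4$ and sparsity $s$, and is tight up to absolute constant factors in $m$ and $s$.

At the optimal dimension $m=\Theta(d/\varepsilon^2)$, unless $\varepsilon$ is exponentially small in $d$, the optimal sparsity is
$$\Theta\Big(\frac1\varepsilon\Big(\sqrt{\log d}+\frac{\log d}{\log(1/\varepsilon)}\Big)\Big).$$
Thus the sparsity $\varepsilon^{-1}\log d$ of the recently proved Nelson–Nguyễn conjecture is optimal for constant $\varepsilon$, but can be beaten as $\varepsilon\to0$. For $s\le c/\varepsilon$, the optimal dimension is $\Theta(\varepsilon^{-2}(d+d^2/\log 2s))$. These results disprove two conjectures of Li and Liu and give their correct forms.

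## 1. Introduction

A random $m\times n$ matrix $\Pi$ is an *$(\varepsilon,\delta)$ oblivious subspace embedding* (OSE) for dimension $d$ if every $U\in\mathbb R^{n\times d}$ with orthonormal columns satisfies
$$\Pr\big(\|U^T\Pi^T\Pi U-I\|>\varepsilon\big)\le\delta .$$
Using norms instead of squared norms changes $\varepsilon$ only by a constant factor. The number $m$ of rows is the size of the sketch. The number $s$ of nonzeros per column is the cost of applying it.

Let $m^*(d,\varepsilon,s)$ be the least $m$ such that, for every $n\ge d$, there is an $(\varepsilon,1/10)$-OSE with $m$ rows and at most $s$ nonzeros per column. We determine this function.

Throughout, $c,C$ and the constants in $\lesssim,\gtrsim,\asymp$ are positive and absolute. Logarithms are natural.

### Previous results

**Upper bounds.** CountSketch has $s=1$ and $m=O(d^2/\varepsilon^2)$ [CW, MM, NN13]. Cohen [Co] obtained $m=O(Bd\log d/\varepsilon^2)$ with $s=O(\varepsilon^{-1}\log_B d)$.

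Nelson and Nguyễn [NN13] conjectured that $m=O((d+\log(1/\delta))/\varepsilon^2)$ and $s=O(\varepsilon^{-1}\log(d/\delta))$ suffice. After progress including [CDDR, CDD, Tr26], Heidary [He] proved this conjecture.

Smaller sparsity is known for two related problems: one-sided embeddings with constant distortion, where $s=O(\sqrt{\log d})$ suffices [BBG+], and Johnson–Lindenstrauss maps in low ambient dimension [HKL+].

**Lower bounds.** Nelson and Nguyễn [NN14] proved that every OSE with $\varepsilon,\delta<1/3$ has
$$m\gtrsim\min\{n,d/\varepsilon^2\}.\tag{1}$$
Their sparsity bounds give $s\gtrsim\log d/\log\log d$ when $m=O(d)$ and $\varepsilon$ is constant.

Li and Liu showed that CountSketch is optimal for $s=1$ [LL1]. In [LL2], for $d\ge\mathrm{poly}(1/\varepsilon)$, they proved

- $m\gtrsim d^2/(\varepsilon^2s^{1+O(\delta)})$ for $s\le1/(2.001\varepsilon)$;
- $m\gtrsim(d/\varepsilon)^{1+1/(4.001\varepsilon s)}/s^{O(\delta)}$ for $\log(1/\varepsilon)\lesssim\varepsilon s\lesssim\log d$.

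They conjectured that $m\gtrsim d^2/\varepsilon^2$ for $s\le c/\varepsilon$, and that $m\gtrsim d^{1+1/\Theta(\varepsilon s)}/\varepsilon^2$ for larger $s$.

### New results

For real $s>0$, define
$$M(d,\varepsilon,s)=\frac d{\varepsilon^2}\min\Big\{d^{1/(\varepsilon s)^2},\ 1+\frac d{\log(2+s)}\Big\}+\frac d\varepsilon\, d^{1/(1+\varepsilon s)} .$$

**Theorem 1.** There is an absolute constant $C$ such that, for all integers $d,s\ge1$ and all $0<\varepsilon\le1/4$,
$$C^{-1}M(d,\varepsilon,Cs)\le m^*(d,\varepsilon,s)\le C\,M(d,\varepsilon,s/C).$$
The lower bound applies to every distribution on matrices with at most $s$ nonzeros per column, as soon as $n\ge500d^2/\varepsilon^4$.

**Corollary 2.**

(a) If $s\le c/\varepsilon$, then
$$m^*(d,\varepsilon,s)\asymp\frac1{\varepsilon^2}\Big(d+\frac{d^2}{\log 2s}\Big).$$

(b) If $C\le B\le cd/\log(d/\varepsilon)$, the least sparsity attainable with at most $Bd/\varepsilon^2$ rows is
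$$\Theta\bigg(\frac1\varepsilon\bigg(\sqrt{\frac{\log d}{\log B}}+\frac{\log d}{\log(B/\varepsilon)}\bigg)\bigg).$$

Part (a) shows that, for $d\ge\log 2s$, the first Li–Liu conjecture fails by exactly a factor $\log 2s$.

Part (b) disproves the second. For $\varepsilon=d^{-1/10}$, sparsity $O(\varepsilon^{-1}\sqrt{\log d})$ suffices with $O(d/\varepsilon^2)$ rows, whereas the conjecture predicts an extra factor $e^{\Omega(\sqrt{\log d})}$. For constant $\varepsilon$ and $B$, part (b) shows that every OSE needs $s\gtrsim\log d$.

The upper bound uses two constructions of the following type. A *stack* has its rows divided into blocks with weights $\alpha_g>0$, where $\sum_g\alpha_g^2=1$. Independently for each column and each block $g$, one uniformly random position receives the entry $\pm\alpha_g$, with a uniformly random sign. *SparseStack* [KN] has $s$ equal blocks, each of weight $s^{-1/2}$.

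**Theorem 3.** Let $\varepsilon,\delta\in(0,1)$, and let $s$ divide $m$. Put
$$p=\log(ed/\delta),\qquad D=d+p,\qquad B=m\varepsilon^2/D,\qquad\Lambda=B\min\{1/\varepsilon,\ D/p\}.$$
There is an absolute constant $C_0$ such that SparseStack is an $(\varepsilon,\delta)$-OSE whenever
$$B\ge C_0\qquad\text{and}\qquad s\ge\frac{C_0}\varepsilon\bigg(\sqrt{\frac p{\log B}}+\frac p{\log\Lambda}\bigg).$$

This contains the Nelson–Nguyễn conjecture as a special case.

For the second construction, let $m$ be a multiple of $L2^L$. The *multiscale stack* has levels $j=0,\dots,L-1$, each with $m/L$ rows. Level $j$ is divided into $2^j$ equal blocks of weight $(L2^j)^{-1/2}$. Each column has $2^L-1$ nonzeros.

**Theorem 4.** If $m\ge d$, the multiscale stack satisfies, for every $U$ with orthonormal columns,
$$\mathbb E\|U^T\Pi^T\Pi U-I\|\lesssim\sqrt{\frac{d+d^2/L}m}.$$

### Ideas

Write $k=\varepsilon s$. The formula for $M$ reflects three obstructions:

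- one column collides with about $k^2$ others, which gives $d^{1/k^2}$;
- a single collision is already too large, which gives $d/\log(2+s)$;
- about $k$ columns meet in one row, which gives $d^{1/(1+k)}$.

For Theorem 3 we use Heidary's creation and annihilation operators and a version of his $d+\ell$ estimate [He]. Taking a moment of order $p$, as he does, costs sparsity $p/\varepsilon$. We replace the moment by an expansion that stops once a term has become small enough. Up to that point the collision pattern is nearly a simple graph with $O(k^2)$ edges, so its norm is $O(k)$.

The lower bound builds on the test subspaces of [NN14, LL1] and the grouping of columns by a shared row in [LL2]. The main new ingredients are a test that examines all scales at once, and the fact that inner products of size at least $1/(16s)$ always carry second moment $\Omega(1/m)$.

We write $u_i^T$ for the rows of $U$ and $|\cdot|$ for the Euclidean norm. Thus $\sum_iu_iu_i^T=I$, $\sum_i|u_i|^2=d$ and $|u_i|\le1$.

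## 2. Reduction to independent entries

The *independent model* of a stack is the matrix $\Gamma$ with independent entries distributed as follows. In a block with $b$ rows and weight $\alpha$, an entry equals each of $\pm\alpha$ with probability $1/(2b)$, and is zero otherwise.

The next lemma combines standard decoupling with the coupling in [He].

**Lemma 5.** Let $\Pi$ be a stack and let $\Gamma,\Gamma'$ be independent copies of its independent model. Put $X=U^T\Pi^T\Pi U-I$ and $Y=U^T\Gamma^T\Gamma'U$. For every nondecreasing convex $f$,
$$\mathbb Ef(\|X\|)\le\mathbb Ef(16\|Y\|).$$

*Proof.* The columns $\pi_i$ are independent centered unit vectors, so $X=\sum_{i\ne j}\langle\pi_i,\pi_j\rangle u_iu_j^T$. Hence $X$ is four times the average, over all $J\subseteq[n]$, of the same sum restricted to $i\in J$, $j\notin J$.

Let $\Pi'$ be an independent copy of $\Pi$. For fixed $J$, the restricted sum has the law of
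$$\mathbb E\big[U^T\Pi^T\Pi'U\ \big|\ (\pi_i)_{i\in J},(\pi'_j)_{j\notin J}\big].$$
Jensen's inequality gives $\mathbb Ef(\|X\|)\le\mathbb Ef(4\|U^T\Pi^T\Pi'U\|)$.

It remains to couple the matrices so that $\mathbb E[\Gamma\mid\Pi]=\Pi/2$, and to apply Jensen again. Treat each block $\zeta$ of each column of $\Gamma$ independently. Let $\beta=\Pr(\zeta\ne0)\ge1-1/e$.

If $\zeta\neq0$, then with probability $1/(2\beta)$ obtain the corresponding block $\pi$ of $\Pi$ by keeping one uniformly chosen nonzero entry of $\zeta$. In all other cases draw $\pi$ afresh. Each alternative has probability $1/2$, and conditionally on either one, $\pi$ has the correct law. By sign symmetry, the conditional mean of $\zeta$ given $\pi$ is $\pi$ in the first alternative and $0$ in the second. ∎

## 3. Proof of Theorem 3

### 3.1 A stopped expansion

A random symmetric $N\times N$ matrix $X$ on a finite probability space $\Omega$ acts by multiplication on $L^2(\Omega;\mathbb R^N)$. Suppose this operator is a finite sum $X=\sum_\tau T_\tau$ of arbitrary linear operators.

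Give each letter $\tau$ a cost $\chi_\tau\ge0$, and fix $p>0$. For a word $w=\tau_1\cdots\tau_t$, put $T_w=T_{\tau_t}\cdots T_{\tau_1}$. Call $w$ *live* if its total cost is less than $p$. The empty word is live.

**Lemma 6.** Suppose that $\|T_\tau T_wv\|\le\lambda_\tau\|T_wv\|$ for every constant function $v$, live word $w$ and letter $\tau$. If $\lambda>0$ and $\sum_\tau\lambda_\tau e^{\chi_\tau}\le\lambda/2$, then
$$\Pr(\|X\|\ge\lambda)\le Ne^{-2p}.$$

*Proof.* Let $R=g(X)$, where $g(x)=1/x$ for $|x|\ge\lambda$ and $g(x)=0$ otherwise. Then $\|R\|\le1/\lambda$, and $R^t=R^{t+1}X$ for $t\ge1$. The matrix $E=RX$ is the spectral projection of $X$ onto $\{|x|\ge\lambda\}$.

Let $v$ be a constant unit vector. Start from $Ev=\sum_\tau RT_\tau v$. Repeatedly replace each term $R^{|w|}T_wv$ with $w$ live by $\sum_\tau R^{|w|+1}T_\tau T_wv$.

Every word that occurs has only live proper prefixes. Its term therefore has norm at most $\prod_i(\lambda_{\tau_i}/\lambda)$. The live words of length $t$ contribute at most $2^{-t}$, which tends to zero. The other words have cost at least $p$, so together they contribute at most
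$$e^{-p}\sum_{t\ge1}\Big(\sum_\tau\lambda_\tau e^{\chi_\tau}/\lambda\Big)^t\le e^{-p}.$$
Thus $\|Ev\|_{L^2}\le e^{-p}$. Summing over an orthonormal basis gives $\Pr(\|X\|\ge\lambda)\le\mathbb E\operatorname{tr}E\le Ne^{-2p}$. ∎

### 3.2 Patterns and operators

Put $q=s/m$. In Lemma 5 we have $Y=s^{-1}(\Xi_1U)^T(\Xi_2U)$. The entries $\xi_{\kappa ri}$ of $\Xi_\kappa$ are independent, equal each of $\pm1$ with probability $q/2$, and are zero otherwise.

Call $x=(\kappa,r,i)$ a *site* with colour $\kappa\in\{1,2\}$, row $r$ and column $i$. A *pattern* is a set of sites. There is an orthogonal decomposition $L^2(\Omega)=\bigoplus_SH_S$ over patterns. Here $H_S$ is the tensor product of the mean-zero functions at sites in $S$ and the constants at the other sites. Vector-valued functions are decomposed coordinatewise.

On functions of a single $\xi_x$, define
$$a_x^*f=q^{-1/2}\xi_x\,\mathbb Ef,\qquad a_xf=q^{-1/2}\,\mathbb E(\xi_xf),\qquad b_x=(1-\mathbb E)\,\xi_x\,(1-\mathbb E).$$
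Extend these operators by the identity at the other sites. They are contractions, $b_x$ is self-adjoint, and operators at distinct sites commute. Multiplication by $\xi_x$ equals
$$\sqrt q\,(a_x^*+a_x)+b_x.$$

The operator $a_x^*$ adds $x$ to the pattern, and vanishes if $x$ is already present. The operator $a_x$ removes $x$, while $b_x$ preserves the pattern. Both vanish if $x$ is absent. In particular, if $\psi$ is supported on patterns of size at most $\ell$, then
$$\sum_x\|a_x\psi\|^2\le\ell\|\psi\|^2.\tag2$$

Call a pattern *simple* if both of the following hold:

- each row contains at most one site of each colour;
- for each pair $(i,j)$, at most one row $r$ contains both $(1,r,i)$ and $(2,r,j)$.

The *defect* of a pattern is the least number of sites whose deletion makes it simple. Passing to a subset does not increase the defect.

Let $O_r$ project onto the patterns that meet row $r$. Let $O'_{\kappa i}$ project onto the patterns having a site of colour $\kappa$ in column $i$. With all sums over $r$ and $i$, define
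$$P_\kappa=\sum a^*_{\kappa ri}(1-O_r)\,e_ru_i^T,\qquad P_\kappa^\circ=\sum a^*_{\kappa ri}O_r\,e_ru_i^T,\qquad G_\kappa=\sum b_{\kappa ri}\,e_ru_i^T,$$
$$Q_\kappa=\sum a^*_{\kappa ri}\,u_ie_r^T,\qquad Q_\kappa^\circ=\sum a^*_{\kappa ri}O'_{\kappa i}\,u_ie_r^T.$$
The first three map $\mathbb R^d$-valued functions to $\mathbb R^m$-valued functions. The last two go in the other direction.

**Lemma 7.** On functions supported on patterns of size at most $\ell$,
$$\|P_\kappa\|\le\sqrt m,\qquad\|Q_\kappa\|\le\sqrt{d+\ell},\qquad\|P^\circ_\kappa\|,\ \|Q^\circ_\kappa\|\le\sqrt{2\ell},\qquad\|G_\kappa\|\le\sqrt\ell .$$
The adjoints satisfy the same bounds. If the patterns also have defect at most $h$, then
$$\|G_1^*G_2\|\le3h+\sqrt\ell.$$

*Proof.* We omit the colour where possible. For deterministic matrices $A_x$,
$$\Big\|\sum_xa_x^*A_x\psi\Big\|^2\le\sum_x\|A_x\psi\|^2+\sum_{x,y}\langle A_xa_y\psi,A_ya_x\psi\rangle.\tag3$$
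Indeed, the terms with $x\ne y$ agree on the two sides by commutation, and the terms with $x=y$ in the last sum are nonnegative.

*The operators $P$ and $P^\circ$.* Fix $r$ and apply (3) to the sites in row $r$, with $A_{ri}=u_i^T$. By Cauchy–Schwarz the last sum is at most $\sum_{i,j}\|u_i^Ta_{rj}\varphi\|^2$. Hence
$$\Big\|\sum_ia^*_{ri}u_i^T\varphi\Big\|^2\le\|\varphi\|^2+\sum_j\|a_{rj}\varphi\|^2 .$$
For $\varphi=(1-O_r)\psi$ the last sum vanishes, and summing over $r$ gives the bound for $P$. For $\varphi=O_r\psi$, use (2) and $\sum_r\|O_r\psi\|^2\le\ell\|\psi\|^2$ to obtain the bound for $P^\circ$.

*The operators $Q$ and $Q^\circ$.* Fix $J\subseteq[n]$ and apply (3) with $A_{ri}=u_ie_r^T$ for $i\in J$. The first sum is $\sum_{i\in J}|u_i|^2\|\psi\|^2$. Put $w_{rr'}=\sum_{j\in J}u_j\,a_{r'j}\psi_r$. The second sum is
$$\sum_{r,r'}\langle w_{rr'},w_{r'r}\rangle\le\sum_{r,r'}\|w_{rr'}\|^2\le\sum_{r,r',j}\|a_{r'j}\psi_r\|^2\le\ell\|\psi\|^2,$$
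where we used $\|U\|=1$ and (2). Taking $J=[n]$ bounds $Q$.

The operator $Q^\circ_\kappa$ preserves the set $J$ of columns occupied in colour $\kappa$. It is therefore block diagonal with respect to $J$. Since $\sum_{i\in J}|u_i|^2\le|J|\le\ell$, each block has squared norm at most $2\ell$.

*The operators $G$.* These preserve patterns, so fix $S$ and diagonalize the commuting operators $b_x$ on $H_S$. On a joint eigenspace, $G_\kappa=Z_\kappa U$. Here $Z_\kappa$ is a matrix with entries in $[-1,1]$, supported on the sites of $S$ of colour $\kappa$. Thus $\|G_\kappa\|\le\|Z_\kappa\|_F\le\sqrt\ell$.

Choose at most $h$ sites whose deletion makes $S$ simple. The rows meeting these sites contain at most $3h$ sites of $S$. They therefore contribute norm at most $3h$ to $Z_1^TZ_2$. The remaining rows contribute at most $\ell$ entries in $[-1,1]$, in *distinct* positions. Their contribution has Frobenius norm at most $\sqrt\ell$.

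Finally, each of the five operators either preserves pattern size or raises it by exactly one. This gives the bounds for the adjoints. ∎

### 3.3 Three letters

Put $V_\kappa=\sqrt q\,(P_\kappa^\circ+Q_\kappa^*)$. Then
$$\Xi_\kappa U=\sqrt q\,P_\kappa+V_\kappa+G_\kappa.$$
The $r$-th coordinate of $P_2\psi$ is supported on patterns with no site of colour $1$ in row $r$. Hence $P_1^*$, $(P_1^\circ)^*$ and $G_1^*$ vanish on the range of $P_2$. Exchanging colours and taking adjoints gives $P_1^*P_2^\circ=P_1^*G_2=0$.

Consequently $Y=T_0+T_1+T_2$, where
$$\begin{aligned}
T_0&=m^{-1}P_1^*Q_2^*+s^{-1}G_1^*G_2,\\
T_1&=m^{-1}(Q_1-Q_1^\circ)P_2,\\
T_2&=m^{-1}Q_1^\circ P_2+s^{-1}(V_1^*V_2+V_1^*G_2+G_1^*V_2).
\end{aligned}$$
These operators act on patterns as follows.

- $T_0$ adds no sites.
- $T_1$ adds one site of each colour in a previously empty row. The new site of colour $1$ lies in a column that had no site of that colour. So the size increases by two and the defect does not increase.
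- $T_2$ increases both size and defect by at most two.

Decompose $Y^T=T_0'+T_1'+T_2'$ in the same way, with the colours exchanged. We apply Lemma 6 to
$$\begin{pmatrix}0&Y\\Y^T&0\end{pmatrix}=\sum_{\tau=0}^2\begin{pmatrix}0&T_\tau\\T'_\tau&0\end{pmatrix},\qquad\chi_0=0,\quad\chi_1=\tfrac14\log B,\quad\chi_2=\tfrac14\log\Lambda .$$

Since $\Lambda\ge B$, a live word applied to a constant produces only patterns with
$$\text{size}\le\frac{8p}{\log B}\le p,\qquad\text{defect}\le\frac{8p}{\log\Lambda}.$$
Between the two factors of the next letter, the size is at most $p+1\le2p$. On such patterns $V_\kappa$ and $V_\kappa^*$ have norm $O(\sqrt{qD})$. By Lemma 7 and the hypotheses of the theorem, we may take
$$\begin{aligned}
\lambda_0&\lesssim\sqrt{\frac Dm}+\frac1s\Big(\frac p{\log\Lambda}+\sqrt{\frac p{\log B}}\Big)\le\varepsilon\,(B^{-1/2}+C_0^{-1}),\\
\lambda_1&\lesssim\sqrt{\frac Dm}=\varepsilon B^{-1/2},\\
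\lambda_2&\lesssim\sqrt{\frac pm}+\frac Dm+\sqrt{\frac{Dp}{ms}}\le\varepsilon\Big(\frac1{\sqrt\Lambda}+\frac1\Lambda+\sqrt{\frac{\log\Lambda}\Lambda}\Big).
\end{aligned}$$
The last line uses $\Lambda\le BD/p$, $\Lambda\le B/\varepsilon$ and $p/s\le\varepsilon\log\Lambda$.

For $C_0$ large, $\lambda_0+B^{1/4}\lambda_1+\Lambda^{1/4}\lambda_2\le\varepsilon/64$. Lemma 6 then gives
$$\Pr(\|Y\|\ge\varepsilon/32)\le2de^{-2p}.$$

Independence of the rows gives $\mathbb E\|Y\|_F^2=d^2/m$. Apply Lemma 5 with $f(x)=(x-\varepsilon/2)_+$, followed by Cauchy–Schwarz:
$$\Pr(\|X\|>\varepsilon)\le\frac{32}\varepsilon\,\mathbb E\big[\|Y\|\mathbf 1_{\|Y\|\ge\varepsilon/32}\big]\le\frac{32d}{\varepsilon\sqrt m}\sqrt{2d}\,e^{-p}\le\frac{32\sqrt2}{\sqrt B}\,de^{-p}\le\delta .$$
This proves Theorem 3. ∎

## 4. Proof of Theorem 4

We use two published inequalities.

**Gaussian series [BBvH].** Let $A_r$ be deterministic $d\times d$ matrices and let $\gamma_r$ be independent standard Gaussians. Then
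$$\mathbb E\Big\|\sum\gamma_rA_r\Big\|\lesssim\sigma+v\log^{3/2}(2d),$$
where $\sigma^2=\max\{\|\sum A_rA_r^T\|,\|\sum A_r^TA_r\|\}$ and $v^2=\|\sum\operatorname{vec}(A_r)\operatorname{vec}(A_r)^T\|$.

**Positive sums [Tr16].** For independent positive semidefinite $N\times N$ matrices $W_r$,
$$\mathbb E\Big\|\sum W_r\Big\|\lesssim\Big\|\sum\mathbb EW_r\Big\|+\log(2N)\,\mathbb E\max_r\|W_r\|.$$

**Lemma 8.** Let $Y_r$ be independent $d\times d$ matrices of rank at most one, with $Y_r$ distributed as $-Y_r$. Suppose that $\sum_r\mathbb E\langle Y_r,A\rangle^2\le\nu\|A\|_F^2$ for all matrices $A$. Put $\rho^4=\sum_r\mathbb E\|Y_r\|^4$. Then

(a) $\mathbb E\|\sum Y_r\|\lesssim\sqrt{\nu d}+\rho\log^2(2d)$;

(b) $\mathbb E\|\sum Y_r\|\lesssim\sqrt\nu\,d^{3/4}+\rho$.

*Proof.* The hypothesis implies that $\sum\mathbb EY_rY_r^T$ and $\sum\mathbb EY_r^TY_r$ are at most $\nu dI$.

(a) Symmetry and Jensen give $\mathbb E\|\sum Y_r\|\lesssim\mathbb E\|\sum\gamma_rY_r\|$. Apply the Gaussian inequality conditionally on the $Y_r$. Since $\|Y_r\|_F=\|Y_r\|$ and $\mathbb E\max\|Y_r\|^2\le\rho^2$, the inequality for positive sums gives
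$$\mathbb E\sigma^2\lesssim\nu d+\rho^2\log2d,\qquad\mathbb Ev^2\lesssim\nu+\rho^2\log2d.$$
The claim follows from $\log^{3}(2d)\lesssim d$.

(b) Let $S=\sum Y_r$ and expand $\mathbb E\operatorname{tr}\,(SS^T)^2$. The terms with four equal indices sum to $\rho^4$. The other nonzero terms consist of two pairs of equal indices. Each of the three pairings contributes at most $d(\nu d)^2$. For the crossing pairing, use $\operatorname{tr}\big((Y_rY_{r'}^T)^2\big)\le\|Y_rY_{r'}^T\|_F^2$. Hence $\mathbb E\|S\|^4\le3\nu^2d^3+\rho^4$. ∎

Put $\eta^2=(d+d^2/L)/m$. By Lemma 5 it suffices to show that $\mathbb E\|\sum_ry_ry_r'^T\|\lesssim\eta$, where primes denote independent copies. For a row $r$ at level $j$,
$$y_r=\alpha_j\sum_i\xi_{ri}u_i,\qquad\alpha_j^2=\frac1{L2^j},\qquad\Pr(\xi_{ri}\ne0)=q_j=\frac1{m\alpha_j^2},$$
with independent symmetric $\xi_{ri}\in\{0,\pm1\}$.

Order the indices so that $|u_1|\ge|u_2|\ge\cdots$. Let $z_r$ be the term of $y_r$ with the first index $i$ for which $\xi_{ri}\neq0$, or zero if there is none. Let $g_r=y_r-z_r$. Then
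$$y_ry_r'^T=z_rz_r'^T+z_rg_r'^T+g_ry_r'^T .$$

**The terms containing $g$.** Conditionally on the support, the signs are independent. Hence $\mathbb Ez_rz_r^T+\mathbb Eg_rg_r^T=\mathbb Ey_ry_r^T=I/m$. Both sums therefore satisfy the hypothesis of Lemma 8 with $\nu=1/m$.

Put $t_i=\alpha_j^2\xi_{ri}^2|u_i|^2$, so that $\mathbb Et_i=|u_i|^2/m$. We use the elementary inequalities
$$\mathbb E\Big|\sum\pm v_i\Big|^4\le3\Big(\sum|v_i|^2\Big)^2,\qquad\Big(\sum t_i-\max t_i\Big)^2\le\sum_{i\ne i'}t_it_{i'},$$
where the signs in the first are independent and uniform. They give
$$\mathbb E|g_r|^4\le\frac{3d^2}{m^2},\qquad\mathbb E|z_r|^4,\ \mathbb E|y_r|^4\le3\Big(\frac{\alpha_j^2d}m+\frac{d^2}{m^2}\Big).$$
The sum of $\alpha_j^2$ over all rows is at most $2m/L^2$. For both sums, therefore,
$$\rho^4\lesssim\frac{d^2}{m^2}\Big(\frac d{L^2}+\frac{d^2}m\Big)\le\eta^4\Big(\frac1d+\frac{L^2}m\Big)\lesssim\frac{\eta^4}{\sqrt d}.$$
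The last step uses $m\ge\max\{d,2^L\}$. Lemma 8(a) bounds both expected norms by $O(\eta)$.

**The main term.** Let $Y_r=z_rz_r'^T$. At level $j$, a given pair $(i,i')$ is selected with probability at most $q_j^2$, and then $Y_r=\pm\alpha_j^2u_iu_{i'}^T$. So every even function $\phi\ge0$ with $\phi(0)=0$ satisfies
$$\sum_r\mathbb E\phi(Y_r)\le\frac1{Lm}\sum_{i,i'}\sum_j\alpha_j^{-4}\,\phi(\alpha_j^2u_iu_{i'}^T).\tag4$$
For fixed $i,i'$, the norms $\alpha_j^2|u_i||u_{i'}|$ form a geometric sequence with ratio $1/2$. Summing geometric series in (4), and using $d^2/(Lm)\le\eta^2$, gives for every $t>0$
$$\sum_r\mathbb E\|Y_r\|\mathbf 1_{\|Y_r\|>t}\le\frac{2\eta^2}t,\qquad\sum_r\mathbb E\|Y_r\|^4\mathbf 1_{\|Y_r\|\le t}\le2\eta^2t^2.\tag5$$

Split each $Y_r$ into three parts according to its norm.

- The parts with $\|Y_r\|>\eta$ contribute at most $2\eta$, by (5).
- The parts with $\|Y_r\|\le\eta/d$ have $\nu\le1/m$ and $\rho^4\le2\eta^4/d^2$. They contribute $O(\eta)$, by Lemma 8(a).
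- For the remaining parts, each pair $(i,i')$ occurs at $O(\log2d)$ levels. Since $\sum_{i,i'}(u_i^TAu_{i'})^2=\|A\|_F^2$, inequality (4) allows
$$\nu\lesssim\frac{\log2d}{Lm}\le\frac{\eta^2\log2d}{d^2}.$$
Also $\rho^4\le2\eta^4$. These parts contribute $O(\eta)$, by Lemma 8(b).

This proves Theorem 4. ∎

## 5. The lower bound in Theorem 1

Let $\Pi$ be an $(\varepsilon,1/10)$-OSE with at most $s$ nonzeros per column, and let $n\ge500d^2/\varepsilon^4$. By (1), $m\gtrsim d/\varepsilon^2$. In this section put
$$k=\varepsilon s,\qquad\tau=\frac1{16s},\qquad t=\max\{\varepsilon,\tau\},$$
$$J=\{j\in\mathbb Z_{\ge0}:t/2<2^j\varepsilon<2\},\qquad L=|J|.$$
Then $1\le L\lesssim\min\{\log(2+s),\log(1/\varepsilon)\}$.

If $d$ is bounded, or $d<4L$, or $k>\log d$, then $M(d,\varepsilon,s)\lesssim d/\varepsilon^2$. Since $M$ is nonincreasing in $s$, we are then done. So assume that $d$ is large, $d\ge4L$ and $k\le\log d$. Put $d_1=\lfloor d/2\rfloor$.

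### 5.1 Two tests

Sample columns $x_1,\dots,x_d$ of $\Pi$ uniformly and independently. For each $j\in J$, also sample $N_j=\lfloor d/(2L)\rfloor4^j$ further columns, which we call the *samples of level $j$*. There are at most $3d/\varepsilon^2$ samples in all, so their indices are distinct with probability at least $0.99$.

Define two events.

- $\mathcal A$: the Gram matrix of $x_1,\dots,x_d$ differs from $I$ by more than $\varepsilon$ in norm.
- $\mathcal B$: $|\langle x_a,y\rangle|>2^j\varepsilon$ for some $a\le d_1$, some $j\in J$ and some sample $y$ of level $j$.

The OSE property gives $\Pr(\mathcal A)\le0.11$.

To bound $\Pr(\mathcal B)$, divide the indices of level $j$ into groups of size $4^j$. From each group form the vector $2^{-j}\sum\pm e_i$ with independent signs. Add the coordinate vectors belonging to $x_1,\dots,x_{d_1}$. When the indices are distinct, this is an orthonormal system of at most $d$ vectors.

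On $\mathcal B$, an off-diagonal entry of the sketched Gram matrix is a random signed sum with one term larger than $\varepsilon$ in absolute value. Such a sum exceeds $\varepsilon$ in absolute value with probability at least $1/2$. Hence $\Pr(\mathcal B)\le0.21$.

Fix a realization of $\Pi$ for which $\Pr(\mathcal A\cup\mathcal B)\le1/3$. Call a column $x$ *good* if $\Pr(\mathcal A\cup\mathcal B\mid x_1=x)\le2/3$. At least half of the columns are good, by Markov's inequality. Replace all other columns by zero, and let $\mu$ be the resulting distribution of a random column.

**Lemma 9.** The distribution $\mu$ has the following properties.

1. Its vectors are $s$-sparse and satisfy $|x|^2\le5/4$. Also $\mathbb E|x|^2\ge3/8$.
2. For samples from $\mu$, $\Pr(\mathcal B)\le1/3$. With probability at least $2/3$, the off-diagonal part of the Gram matrix of $d$ samples has norm at most $2\varepsilon$.
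3. For every $x$ in its support and every $0<\theta\le\varepsilon$, we have $\mu\{y:|\langle x,y\rangle|>\theta\}\lesssim\varepsilon^2/(\theta^2d)$.
4. For every $x$ in its support, $\sum_jN_j\,\mu\{y:|\langle x,y\rangle|>2^j\varepsilon\}\le\log3$.

*Proof.* Good columns have squared norm in $[1-\varepsilon,1+\varepsilon]$, which gives property 1.

Zeroing columns cannot create $\mathcal B$, and cannot increase the norm of the off-diagonal Gram matrix. This gives property 2.

It suffices to prove properties 3 and 4 for good $x$ and the original column distribution. Outside $\mathcal A$, we have $\sum_{a\ge2}\langle x_1,x_a\rangle^2\le\varepsilon^2$. So the binomial variable $\#\{a\ge2:|\langle x,x_a\rangle|>\theta\}$ is at most $\varepsilon^2/\theta^2$ with probability at least $1/3$. By Chebyshev's inequality its mean is at most $\max\{2\varepsilon^2/\theta^2,12\}$. This gives property 3.

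Finally, if $q_j$ denotes the $j$-th probability in property 4, then $1/3\le\prod_j(1-q_j)^{N_j}\le\exp(-\sum_jN_jq_j)$. ∎

From now on all samples come from $\mu$. Let $Z=\langle x,y\rangle$ for two independent samples.

### 5.2 The second moment of an inner product

**Lemma 10.** $\mathbb EZ^2\mathbf 1_{|Z|>t}\lesssim\varepsilon^2L/d^2$.

*Proof.* Let $W$ count the pairs witnessing $\mathcal B$. Disjoint pairs are independent. Given one pair, the expected number of other witnessing pairs that share a sample with it is $O(1)$, by properties 3 and 4. Thus $\mathbb EW^2\le(\mathbb EW)^2+C\,\mathbb EW$. Since $(\mathbb EW)^2\le\Pr(W>0)\,\mathbb EW^2\le\mathbb EW^2/3$, we get $\mathbb EW\lesssim1$.

If $|Z|>t$, some $j\in J$ satisfies $2^j\varepsilon<|Z|\le2^{j+1}\varepsilon$. Therefore
$$\mathbb EW=d_1\sum_jN_j\Pr(|Z|>2^j\varepsilon)\gtrsim\frac{d^2}{L\varepsilon^2}\,\mathbb EZ^2\mathbf 1_{|Z|>t}.\qquad∎$$

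**Lemma 11.** $\mathbb EZ^2\mathbf 1_{|Z|>\tau}\ge1/(32m)$.

*Proof.* Write $x(r)$ for the $r$-th coordinate of $x$. Put
$$w_r=\mathbb Ex(r)^2,\qquad q_r=\Pr(x(r)\ne0),\qquad R=\{r:w_r\ge q_r/(8s)\}.$$
Since $\sum q_r\le s$, we have $\sum_{r\in R}w_r\ge1/4$. Hence $W:=\sum_{r\in R}w_r^2\ge1/(16m)$.

Let $Z_R=\sum_{r\in R}x(r)y(r)$. Then
$$\mathbb EZZ_R=\sum_{r\in R}\sum_{r'\in[m]}\big(\mathbb Ex(r)x(r')\big)^2\ge\mathbb EZ_R^2\ge W.$$
By Cauchy–Schwarz, $\mathbb EZ^2\mathbf 1_{Z_R\ne0}\ge(\mathbb EZZ_R)^2/\mathbb EZ_R^2\ge W$. On the other hand, $\Pr(Z_R\ne0)\le\sum_{r\in R}q_r^2\le64s^2W$. Therefore
$$\mathbb EZ^2\mathbf 1_{|Z|>\tau}\ge W-64\tau^2s^2W=3W/4.\qquad∎$$

If $k\le1/16$, then $t=\tau$, and the two lemmas give
$$m\gtrsim\frac{d^2}{\varepsilon^2L}\gtrsim\frac{d^2}{\varepsilon^2\log(2+s)}+\frac{d^2}\varepsilon.$$
Together with (1), this gives $m\gtrsim M(d,\varepsilon,s)$. From now on assume $k>1/16$, so that $\tau<t=\varepsilon$.

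### 5.3 Columns with many neighbours

We prove that
$$m\gtrsim\frac d{\varepsilon^2}\min\Big\{d^{c/k^2},\ 1+\frac d{\log(2+s)}\Big\}.\tag6$$
If $\mathbb EZ^2\mathbf 1_{|Z|>\varepsilon}\ge1/(64m)$, this follows from Lemma 10 and (1).

Otherwise, Lemma 11 gives $\mathbb EZ^2\mathbf 1_{\tau<|Z|\le\varepsilon}\ge1/(64m)$. So for some integer $i\ge0$ with $\theta=2^i\tau<\varepsilon$, the range $\theta<|Z|\le2\theta$ contributes at least $2^{-i}/(128m)$. Hence
$$\Pr(|Z|>\theta)\gtrsim\frac{2^{-i}}{m\theta^2}.$$

Call $x$ and $y$ *neighbours* if $|\langle x,y\rangle|>\theta$. Let $\rho(x)$ be the measure of the set of neighbours of $x$. Put
$$h=\lceil4\varepsilon^2/\theta^2\rceil\asymp4^{-i}k^2,\qquad B=m\varepsilon^2/d\gtrsim1.$$
Then $h\lesssim\log^2d$, and property 3 gives $\rho(x)\lesssim h/d$ on the support of $\mu$.

Given samples $x_1,\dots,x_{d_1}$, let $\Phi$ be the measure of the set of vectors with at least $h$ neighbours among these samples. By Jensen's inequality,
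$$\mathbb E\Phi\ge\mathbb E_x\binom{d_1}h\rho(x)^h(1-\rho(x))^{d_1}\ge\mathbb E_x\Big(\frac{cd\rho(x)}h\Big)^h\ge\Big(\frac{c'2^{-i}}B\Big)^h\ge(2+B)^{-Ck^2}.$$
The last step uses $h(1+i)\lesssim k^2$.

Replacing one sample $x_a$ by $x_a'$ changes $\Phi$ by at most $\rho(x_a)+\rho(x_a')\lesssim h/d$. The Efron–Stein inequality therefore gives $\operatorname{Var}\Phi\lesssim h^2/d\lesssim(\log^4d)/d$.

Suppose that $\mathbb E\Phi\ge d^{-1/4}$. Then $\Phi\ge d^{-1/4}/2$ with probability $1-o(1)$ as $d\to\infty$. Consequently, with probability $1-o(1)$, one of the other $d-d_1$ samples has $h$ neighbours among the first $d_1$. Its row of the off-diagonal Gram matrix has norm greater than $\theta\sqrt h\ge2\varepsilon$. This contradicts property 2.

Hence $(2+B)^{Ck^2}\ge d^{1/4}$. Since $B\gtrsim1$, this proves (6).

### 5.4 Crowded rows

We prove that
$$m\gtrsim\frac d\varepsilon\min\{d^{1/2},d^{c/k}\}.\tag7$$
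The *mass* of a class of entries means their contribution to $\mathbb E|x|^2$. Entries with $x(r)^2\le1/(8s)$ have mass at most $1/8$. So one of the following two cases holds.

**Case 1: entries with $x(r)^2>2\varepsilon$ have mass at least $1/8$.**

Let $\tilde x$ retain only these entries. Put $\tilde Z=\langle\tilde x,\tilde y\rangle$ and $W=\sum_r(\mathbb E\tilde x(r)^2)^2\ge1/(64m)$. Then $|\tilde Z|\le2$, and
$$\mathbb EZ\tilde Z=\sum_{r,r'}\big(\mathbb Ex(r)\tilde x(r')\big)^2\ge W,\qquad\mathbb E|\tilde Z|\le\sum_r(\mathbb E|\tilde x(r)|)^2\le\frac W{2\varepsilon}.$$
Combining these with Lemma 10 gives
$$\frac W2\le\mathbb E|Z\tilde Z|\mathbf 1_{|Z|>\varepsilon}\le\frac2\varepsilon\,\mathbb EZ^2\mathbf 1_{|Z|>\varepsilon}\lesssim\frac{\varepsilon L}{d^2}\lesssim\frac1{d^2}.$$
Thus $m\gtrsim d^2$. Taking the geometric mean with $m\gtrsim d/\varepsilon^2$ gives $m\gtrsim d^{3/2}/\varepsilon$.

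**Case 2: entries with $1/(8s)<x(r)^2\le2\varepsilon$ have mass at least $1/8$.**

There is an integer $i\ge0$, with $\theta=2^i/(8s)<2\varepsilon$, such that the entries with $\theta<x(r)^2\le2\theta$ have mass at least $\gamma=2^{-i-4}$. Call an entry *heavy* if its square exceeds $\theta$. A sample has at least $\gamma/(2\theta)$ heavy entries on average, and never more than $2/\theta$.

Attach an independent uniform label in $[0,1]$ to each sample, so that the sample space has no atoms. Outside any set of measure at most $\gamma/8$, the integral of the number of heavy entries is at least $\gamma/(4\theta)$. Averaging over the $2m$ choices of a row and a sign, we find outside that set a *cell* of measure exactly $\gamma/(8m\theta)$ whose vectors all have a heavy entry in the same row, with the same sign. Repeating this produces at least $m\theta$ disjoint cells.

Put $h=1+\lceil5\varepsilon/\theta\rceil\asymp2^{-i}k$. For $h$ independent samples from one cell, let
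$$F=\frac1h\sum_{a\ne b}\langle x_a,x_b\rangle.$$
This is a Rayleigh quotient of their off-diagonal Gram matrix. We have $F\le2(h-1)$ and $\mathbb EF=(h-1)|\mathbb Ex_1|^2\ge(h-1)\theta$. Hence, with probability at least $\theta/4$,
$$F\ge(h-1)\theta/2>2\varepsilon.$$

Now draw a Poisson number of samples from $\mu$, with mean $d/2$. The contents of different cells are independent. Each cell receives a Poisson number of samples with mean $\lambda=\gamma d/(16m\theta)$, and
$$\frac\lambda h\asymp\frac{2^{-i}d}{m\varepsilon}\lesssim1.$$
A given cell therefore receives exactly $h$ samples with probability at least
$$e^{-\lambda}(\lambda/h)^h\ge(2+m\varepsilon/d)^{-Ck}.$$

With probability $1-o(1)$ there are at most $d$ samples in total. By property 2, the probability that some cell receives exactly $h$ samples and has $F>2\varepsilon$ is thus at most $1/2$. By independence, the sum of these probabilities over the cells is at most $\log2$. It follows that
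$$(2+m\varepsilon/d)^{Ck}\gtrsim m\theta^2\gtrsim\frac d{k^2}\ge\frac d{\log^2d}.$$
For large $d$ the left side is therefore at least $\sqrt d$. Since $m\varepsilon/d\gtrsim1$, this proves (7).

As $k>1/16$, inequalities (6) and (7) give $m\gtrsim M(d,\varepsilon,Cs)$ for a sufficiently large $C$. ∎

## 6. The upper bound in Theorem 1, and Corollary 2

**Upper bound.** Let $K$ be a large absolute constant. Put $k=\varepsilon s/K$ and $p=\log(10ed)$, so that $D=d+p\asymp d$. We first claim that, if $k\ge1$,
$$m^*(d,\varepsilon,s)\lesssim\frac{d^{1+1/k^2}}{\varepsilon^2}+\frac{d^{1+1/(1+k)}}\varepsilon.\tag8$$
Replacing $k$ by $k_0=\min\{k,p\}$ changes the right side by at most a constant factor. Take $m$ to be a large constant times the right side. The parameters of Theorem 3 then satisfy $B\ge C_0$ and
$$\log B\gtrsim p/k_0^2,\qquad\log(B/\varepsilon)\gtrsim p/k_0,\qquad\log(BD/p)\gtrsim p.$$
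So Theorem 3 applies with an integer sparsity $s_0\asymp k_0/\varepsilon$, and $s_0\le s$ when $K$ is large. Since $s_0\lesssim p/\varepsilon\lesssim m$, rounding $m$ up to a multiple of $s_0$ costs only a constant factor. This proves (8).

Next, for every $k$,
$$m^*(d,\varepsilon,s)\lesssim\frac d{\varepsilon^2}\Big(1+\frac d{\log(2+s)}\Big).\tag9$$
For $k\ge p$ this follows from (8). For $k<p$, apply Theorem 4 and Markov's inequality with $L=\lfloor\log_2(s+1)\rfloor$. In this case $s\lesssim p/\varepsilon$, so $L2^L\lesssim d/\varepsilon^2$ and the divisibility condition costs only a constant factor.

For $k\ge1$, (8) and (9) together give $m^*\lesssim M(d,\varepsilon,s/K)$. For $k<1$, we have $d^{1/k^2}\ge d$, so (9) alone suffices. This completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** Let $C_1$ be the constant in Theorem 1.

(a) If $C_1\varepsilon s\le1$, then on both sides of Theorem 1 the minimum in $M$ is $\asymp1+d/\log2s$. The last term of $M$ is at most $d^2/\varepsilon\lesssim d^2/(\varepsilon^2\log2s)$.

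(b) Put
$$k_1=\sqrt{\frac{\log d}{\log B}}\ge1,\qquad k_2=\frac{\log d}{\log(B/\varepsilon)}.$$
If $\varepsilon s/C_1\ge2(k_1+k_2)$, then $M(d,\varepsilon,s/C_1)\le2\sqrt B\,d/\varepsilon^2$. So $Bd/\varepsilon^2$ rows suffice once $B\ge4C_1^2$.

Conversely, suppose that $m^*\le Bd/\varepsilon^2$. Then $M(d,\varepsilon,C_1s)\le C_1Bd/\varepsilon^2$. The last term of $M$ gives $1+\varepsilon s\gtrsim k_2$. The first term gives either $\varepsilon s\gtrsim k_1$ or $\log(2+C_1s)\ge d/(C_1B)$. In the latter case, $B\le cd/\log(d/\varepsilon)$ with $c$ small forces $s\ge d/\varepsilon$. In both cases $\varepsilon s\gtrsim k_1+k_2$. ∎

**What remains open.** Theorem 1 does not identify the constants in the exponents of $d$, since these correspond to constant factors in $s$. Theorem 3 covers every failure probability, but we have proved matching lower bounds only for constant failure probability.
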